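\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\ul}{\underline}
\nc{\wt}{\widetilde}
\nc{\wh}{\widehat}
\nc{\thmref}[1]{Theorem~\ref{#1}}
\nc{\propref}[1]{Proposition~\ref{#1}}
\nc{\lemref}[1]{Lemma~\ref{#1}}
\nc{\corref}[1]{Corollary~\ref{#1}}
\nc{\secref}[1]{Sect.~\ref{#1}}
\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}
\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}\nc{\CR}{\mathcal R}
\nc{\CS}{\mathcal S}\nc{\CZ}{\mathcal Z}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}\nc{\BP}{\mathbb P}
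\nc{\bO}{\mathbf O}\nc{\sfe}{\mathsf e}\nc{\sT}{\mathsf T}
\nc{\fL}{\mathfrak L}\nc{\fp}{\mathfrak p}
\nc{\cG}{{\check G}}\nc{\cT}{{\check T}}\nc{\cg}{{\check{\mathfrak g}}}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}
\nc{\uHom}{\ul{\on{Hom}}}\nc{\uEnd}{\ul{\on{End}}}
\nc{\Rep}{\on{Rep}}\nc{\QCoh}{\on{QCoh}}\nc{\Sym}{\on{Sym}}
\nc{\Gr}{\on{Gr}}\nc{\Bun}{\on{Bun}}\nc{\Sat}{\on{Sat}}\nc{\Sph}{\on{Sph}}
\nc{\IC}{\on{IC}}\nc{\ICs}{\on{IC}^{\frac{\infty}{2}}}
\nc{\id}{\on{id}}\nc{\gr}{\on{gr}}\nc{\Lis}{\on{Lis}}
\nc{\pH}{{}^p\!H}\nc{\He}{\on{H}}

\begin{document}

\title{Arthur parameters of perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The semi-infinite intersection cohomology sheaf is a Hecke eigensheaf with respect to the dual torus.
We show that every irreducible perverse sheaf on which Hecke functors act has a property of this kind.
It determines a homomorphism from $SL_2$ to the dual group, and up to less tempered terms the Hecke functors
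act on it through the centralizer. We deduce that automorphic sheaves with arbitrary ramification have Arthur
parameters, and that Steinberg's tensor product theorem holds for all perverse sheaves on the affine Grassmannian.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The goal}

\sssec{}

Let $G$ be a connected reductive group and $\cG$ its Langlands dual. The semi-infinite intersection cohomology sheaf
$\ICs$, constructed by Gaitsgory in \cite{Ga1}, satisfies the identity
\begin{equation} \label{e:model}
\ICs\star V\simeq \bigoplus_\mu\, V(\mu)\otimes t^\mu\cdot \ICs[-\langle \mu,2\check\rho\rangle], \qquad V\in \Rep(\cG).
\end{equation}
In other words, the Hecke functors act on it through the dual torus $\cT$. This identity connects $\ICs$ with Eisenstein
series, with the small quantum group, and with the semi-infinite flag space.

\medskip

A few other sheaves are known to satisfy similar identities, with other subgroups in place of $\cT$. For the unit of the
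Satake category the subgroup is $\cG$. For the intersection cohomology sheaf of the space of quasi-maps to a spherical variety,
modulo certain negligible sheaves, it is the Gaitsgory--Nadler group \cite{GN}. For the constant sheaf on $\Bun_G$ it is the center
of $\cG$, and the terms are placed in the cohomological degrees given by the principal $SL_2$. In each case the proof uses the
geometry of the sheaf in question.

\medskip

Arthur's conjectures \cite{Ar} suggest that these identities are instances of a law that holds for \emph{every} irreducible object.
The goal of this paper is to prove such a law.

\sssec{}

Let $Y$ be a stack on whose sheaves the Hecke functors act. It may be the affine Grassmannian, a space of quasi-maps, or $\Bun_G$ with
an arbitrary level structure away from the point of modification. Let $\CF$ be an irreducible perverse sheaf on $Y$. No condition
of equivariance or of singular support is imposed. In positive characteristic we ask that $\CF$ be pure, see \secref{sss:contexts}.

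\medskip

For a nilpotent orbit $\bO\subset \cg$, let $Z_\bO$ be the centralizer of the corresponding homomorphism $SL_2\to \cG$.
For $V\in \Rep(\cG)$, let $V=\bigoplus V_i$ be the decomposition into weight spaces for the diagonal torus of $SL_2$.

\medskip

Our main result, \thmref{t:main}, attaches to $\CF$ a nilpotent orbit $\bO$, which we call its \emph{type}. It says that the semisimple
perverse sheaves of type $\bO$ form a module category over $\Rep(Z_\bO)$, and that
\begin{equation} \label{e:intro}
\CF\star V\simeq \bigoplus_i\, (\CF\otimes V_i)[-i]\ \oplus\ (\text{shifts of irreducible sheaves of strictly larger type}).
\end{equation}

\ssec{Relation to earlier work}

\sssec{}

Arinkin and Gaitsgory \cite{AG} used the derived Satake equivalence to filter automorphic categories by nilpotent orbits, as a counterpart
of Arthur's $SL_2$. The definition makes no reference to perverse sheaves. F\ae rgeman and Raskin \cite{FR} treated the zero orbit
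for D-modules on $\Bun_G$: the tempered quotient inherits a t-structure, for which the Hecke functors are t-exact. Theirs is the result
closest to ours. We treat all orbits, all level structures and all characteristics, whereas \cite{FR} also covers non-holonomic D-modules.

\sssec{}

For cusp forms over function fields, Arthur parameters were recently constructed by Gaitsgory, V.~Lafforgue and Raskin \cite{GLR}
in the unramified case, by means of the geometric Langlands equivalence. The preprints \cite{OA} treat cusp forms of arbitrary level.
These works concern functions. We use neither them nor the geometric Langlands equivalence.

\medskip

For sheaves with ramification, Jakob and Yun \cite[Appendix A]{JY} extracted Langlands parameters from semisimple module categories,
in the situation of rigid automorphic data, where the Hecke functors are t-exact.

\sssec{}

Several of the ideas that we use are borrowed. The identification of Arthur's $SL_2$ with a Lefschetz $SL_2$ goes back to \cite{Ar}; for graded eigensheaves
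see, e.g., \cite{FN}. Ginzburg \cite{Gi} observed that the Chern class of the determinant bundle defines an element of $\cg$. The passage from a tensor
derivation to a structure of category over $\cg$ is taken from \cite{AB}. Finally, discarding lower terms in order to make a centralizer act is the pattern of Lusztig's theory of cells,
in the form given to it by Bezrukavnikov \cite{Be}. There the nilpotent element comes from monodromy and not from a Lefschetz operator.

\ssec{What is proved in this paper?}

\sssec{}

We prove \eqref{e:intro} in \secref{s:type}. The Lefschetz operator lets functions on $\cg$ act on semisimple complexes. Irreducibility of $\CF$
then produces a prime ideal of $\CO(\cg)$, and this ideal cuts out the closure of $\bO$. Modulo sheaves of larger type, our category lives over the orbit $\bO$ itself,
so representations of the stabilizer act on it. The hard Lefschetz theorem shows that representations of $Z_\bO$ preserve perversity.

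\sssec{}

In \secref{s:AG} we identify the filtration by type with the filtration of Arinkin and Gaitsgory (\thmref{t:AG}). In particular, on constructible complexes every step of the latter is
compatible with the perverse t-structure.

\sssec{}

In \secref{s:global} we take $Y=\Bun_G$, with any level structure, and let the point of modification move along the curve. We attach to every irreducible $\CF$
a reductive subgroup $H\subset Z_\bO$ and a semisimple local system $\sigma$ for the group $\on{Norm}(H)/H$ (\thmref{t:global}).

\medskip

If the Hecke transforms of $\CF$ are lisse along the curve, then $H$ is trivial, and $(\sigma,\bO)$ is an Arthur parameter $\psi$. The sheaves related to $\CF$ by Hecke functors
then form a packet, on which the representations of the centralizer $S_\psi$ act. For finite $S_\psi$, the members of the packet are indexed by the irreducible projective representations,
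with a fixed multiplier, of a subgroup of $S_\psi$.

\medskip

In general $(H,\sigma)$ plays the role of the $L$-group from which $\CF$ is lifted. If a perverse Hecke eigensheaf pairs non-trivially with $\CF$, then its eigenvalue
factors through this $L$-group (\thmref{t:functoriality}).

\sssec{}

In \secref{s:Steinberg} we return to the setting of \cite{Ga1}. For $G$ adjoint, we show that every irreducible perverse sheaf on the affine Grassmannian is uniquely of the form
$\CR\star V^\lambda$ with $\CR$ \emph{restricted} (\thmref{t:Steinberg}). This was known under Iwahori and Whittaker equivariance conditions, see \cite{ABBGM,AR}. It yields a classification of
the irreducible objects, at all levels, in the Hecke model of \cite{ABBGM} for perverse sheaves on the semi-infinite flag space.

\ssec{What is left open?}

We do not show that every parameter occurs, and we do not count the packets with a given parameter. Packets are always semisimple module categories, but we identify them
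with categories of projective representations only in the cases of Theorems \ref{t:global}(d) and \ref{t:Steinberg}. We make no claims about automorphic functions.

\ssec{Background and conventions}

\sssec{} \label{sss:contexts}

We denote the ground field by $k$ and the field of coefficients by $\sfe$. We work in one of three settings:

\smallskip

\noindent(i) $k=\sfe=\BC$, and sheaves are algebraically constructible sheaves in the analytic topology.

\smallskip

\noindent(ii) $k=\sfe=\BC$, and sheaves are holonomic D-modules, possibly irregular.

\smallskip

\noindent(iii) $k=\ol{\mathbb F}_q$, $\sfe=\ol{\mathbb Q}_\ell$, and all spaces are defined over a finite subfield. In this case ``irreducible perverse sheaf''
always means one that comes from a pure perverse sheaf over a finite subfield. This includes all constituents of mixed complexes. Tate twists are trivialized.

\smallskip

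In all three cases $\sfe$ is uncountable. Reductive groups over $\sfe$ may be disconnected, and $\Rep(K)$ denotes the abelian category of finite-dimensional representations of $K$.

\sssec{} \label{sss:ss}

Let $Y$ be an algebraic stack locally of finite type. We write $D(Y)$ for the triangulated category of constructible complexes $\CK$ with finitely many non-zero perverse
cohomologies $\pH^i(\CK)$. If $Y$ is a rising union of closed substacks of this kind, $D(Y)$ is the union of their categories. The \emph{constituents} of $\CK$ are the irreducible subquotients of the $\pH^i(\CK)$.

\medskip

A perverse sheaf is \emph{semisimple} if it is a locally finite direct sum of irreducible ones. A complex $\CK$ is semisimple if it is isomorphic to
$\bigoplus \pH^i(\CK)[-i]$ and each $\pH^i(\CK)$ is semisimple. Such complexes form a full subcategory $\CS(Y)\subset D(Y)$.

\medskip

A morphism between the perverse cohomologies of two semisimple complexes lifts to a morphism of complexes. Hence, a morphism in $\CS(Y)$ that is surjective on all $\pH^i$ is a split
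epimorphism. The endomorphisms of an object of $\CS(Y)$ that vanish on all $\pH^i$ form a nilpotent ideal.

\sssec{} \label{sss:DT}

Our main input is the decomposition theorem, together with the relative hard Lefschetz theorem. Let $f$ be a representable projective morphism, $\CL$ a relatively ample line bundle,
and $P$ a semisimple perverse sheaf. Then $f_*P$ is a semisimple complex, and the maps
$$c_1(\CL)^i:\pH^{-i}(f_*P)\to \pH^i(f_*P), \qquad i\geq 0,$$
are isomorphisms. For schemes, this is proved in \cite{BBD} in case (iii) and in \cite{Mo} in cases (i) and (ii). The case of stacks follows: the last assertion and the semisimplicity
of $\pH^i(f_*P)$ can be checked on a smooth cover, and the splitting is then given by Deligne's criterion.

\section{Hecke stacks and the Lefschetz operator}

\ssec{Hecke stacks}

\sssec{}

Let $\fL^+(G)\subset \fL(G)$ be the arc and loop groups of $G$, and let $\Gr_G=\fL(G)/\fL^+(G)$. Let $\Sph(G)$ be the bounded constructible $\fL^+(G)$-equivariant derived category of $\Gr_G$,
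and let $\Sat:\Rep(\cG)\to \Sph(G)$ be the geometric Satake functor \cite{MV}.

\medskip

Let $Y$ be a rising union of closed algebraic substacks $Y_n$, locally of finite type. Suppose we are given an $\fL^+(G)$-torsor $\wh{Y}\to Y$, and an extension of the action of $\fL^+(G)$
on $\wh{Y}$ to an action of $\fL(G)$. We obtain two maps
$$Y\overset{\on{pr}}\longleftarrow Y\wt\times \Gr_G:=\wh{Y}\overset{\fL^+(G)}\times \Gr_G\overset{\on{act}}\longrightarrow Y.$$
We call $Y$ a \emph{Hecke stack} if $\on{act}$ sends each $Y_n\wt\times \ol\Gr{}^\lambda_G$ into some $Y_m$. The resulting morphisms are projective.

\medskip

The category $\Sph(G)$ then acts on $D(Y)$ on the right. For $V\in \Rep(\cG)$ we write
$$\CK\star V:=\on{act}_!(\CK\wt\boxtimes \Sat(V)).$$
By \secref{sss:DT}, this functor preserves $\CS(Y)$.

\sssec{}

The affine Grassmannian is a Hecke stack. For a smooth projective curve $X$ with a point $x$, so is $\Bun_G$, with any level structure away from $x$. So is the stack of $G$-bundles on $X$ with a
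section over $X-x$ of the bundle associated with an affine $G$-variety. The stack $(\ol\Bun_N)_{\infty\cdot x}$ of \cite[Sect. 3.1]{Ga1} is an open part of a stack of the last kind, and is also a Hecke stack.

\ssec{Central transformations} \label{ss:central}

\sssec{}

Let $K$ be a reductive group. By a \emph{$K$-category} we mean an essentially small additive $\sfe$-linear category $\CM$ with a right action of $\Rep(K)$.

\medskip

Its de-equivariantization $\ul\CM$ has the same objects. The space of morphisms $\uHom(l,m)$ is the rational $K$-module determined by
$$\Hom_K(V,\uHom(l,m))=\Hom_\CM(l\otimes V,m).$$
In $\ul\CM$, the object $m\otimes V$ is canonically the tensor product of $m$ with the vector space underlying $V$. We let $\CZ(\CM)$ be the largest rational $K$-submodule of the center of the
category $\ul\CM$. It is a commutative algebra.

\sssec{}

A \emph{central transformation} from $V$ to $V'$ is a family of morphisms $f_m:m\otimes V\to m\otimes V'$, natural in $m$, such that for every $W$ the symmetry of $\Rep(K)$ carries
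$f_{m\otimes W}$ to $f_m\otimes \id_W$.

\medskip

Every morphism in $\ul\CM$ is a sum of components of morphisms $l\otimes W\to m$ in $\CM$. Therefore, central transformations are the same as elements of
$$\bigl(\CZ(\CM)\otimes \Hom(V,V')\bigr)^K.$$
This identification respects compositions and tensor products.

\ssec{The Lefschetz operator}

\sssec{}

Choose a faithful representation of $G$. A modification of $G$-bundles on the disc then gives a pair of lattices, and hence their relative determinant line.
The first Chern class of this line bundle defines a morphism
$$\eta_V:\Sat(V)\to \Sat(V)[2]$$
in $\Sph(G)$, natural in $V$. We use the same symbol for the induced morphism $\CK\star V\to \CK\star V[2]$.

\medskip

The determinant line bundle or its inverse is relatively ample for $\on{act}$. So, for a semisimple perverse sheaf $P$ we have
\begin{equation} \label{e:HL}
\eta_V^i:\pH^{-i}(P\star V)\overset{\sim}\longrightarrow \pH^i(P\star V), \qquad i\geq 0.
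\end{equation}

\begin{lem} \label{l:eta} \hfill

\noindent{\em(a)} We have $\eta_{V\otimes W}=\eta_V\star \id_W+\id_V\star \eta_W$.

\noindent{\em(b)} The symmetry $V\otimes W\simeq W\otimes V$ carries $\eta_V\star \id_W$ to $\id_W\star \eta_V$.
\end{lem}

\begin{proof}

Point (a) holds because relative determinants are multiplicative under composition of modifications.

\medskip

For (b), consider the local Hecke stack over $\BA^1$ of modifications at two points, a variable point $u$ and the point $0$. Place $\Sat(V)$ at $u$ and $\Sat(W)$ at $0$, and convolve
them in the two possible orders. Both results are universally locally acyclic (ULA) over $\BA^1$. Over $u\neq 0$ they are canonically isomorphic, and this isomorphism respects the
Chern class of the determinant line of the modification at $u$.

\medskip

Now take nearby cycles at $u=0$. On ULA objects this functor agrees with restriction to the special fiber. It turns our isomorphism into the symmetry, up to a sign, by the definition of the
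latter. It turns the two Chern classes into $\eta_V\star \id_W$ and $\id_W\star\eta_V$.

\end{proof}

\sssec{}

Set $\wt{G}:=\cG\times \BG_m$, and write $\langle i\rangle$ for the twist by the character $t^i$ of $\BG_m$. We make $\CS(Y)$ a $\wt{G}$-category by letting $\langle i\rangle$ act as the shift $[-i]$.
We let $t\in \BG_m$ act on $\cg$ by $t^{-2}$, so that linear functions on $\cg$ have weight $2$.

\medskip

By \lemref{l:eta}(b), $\eta_V$ is a central transformation from $V$ to $V\langle -2\rangle$. By \lemref{l:eta}(a), the $\eta_V$ form a derivation of the fiber functor of $\Rep(\cG)$, with coefficients in the
commutative algebra $\CZ(\CS(Y))$. Such a derivation is an element of $\CZ(\CS(Y))\otimes \cg$. Thus, we obtain a $\wt{G}$-equivariant homomorphism of algebras
\begin{equation} \label{e:moment}
\CO(\cg)\to \CZ(\CS(Y)),
\end{equation}
under which the tautological map $\cg\to \End(V)$ goes to $\eta_V$.

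\section{Digression: module categories over an orbit}

This section is purely algebraic. Throughout, $K$ is a reductive group.

\ssec{Passing to the stabilizer}

\sssec{}

Let $\ol{Q}$ be an affine $K$-variety with an open orbit $Q$. Let $q\in Q$ be a point, $L$ its stabilizer, and $J\subset \CO(\ol{Q})$ the ideal of $\ol{Q}-Q$. The group $L$ need not be reductive.

\medskip

Let $\CM$ be an idempotent complete $K$-category with an equivariant homomorphism $\CO(\ol{Q})\to \CZ(\CM)$. We say that $\CM$ \emph{lives over} $Q$ if
$$J\cdot \uEnd(m)=\uEnd(m) \quad\text{for all } m\in \CM.$$

\begin{prop} \label{p:extend}
Suppose that $\CM$ lives over $Q$.

\smallskip

\noindent{\em(a)} The action of $\Rep(K)$ on $\CM$ extends canonically to an action of $\Rep(L)$. The central transformation given by an equivariant map
$f:\ol{Q}\to \Hom(V,V')$ equals $\id\otimes f(q)$.

\smallskip

\noindent{\em(b)} For $m\in \CM$, the functor $m\otimes -$ takes short exact sequences in $\Rep(L)$ to split ones.

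\smallskip

\noindent{\em(c)} Let $(K',\ol{Q}{}',q',\CM')$ be a second set of such data. Suppose given a homomorphism $K'\to K$ and an equivariant map $\ol{Q}{}'\to \ol{Q}$ that sends $q'$ to $q$.
Let $F:\CM\to \CM'$ be a $\Rep(K)$-linear functor such that the induced functor $\ul\CM\to \ul\CM'$ is $\CO(\ol{Q})$-linear. Then $F$ is canonically $\Rep(L)$-linear. This structure is compatible with
composition of such functors and with $\Rep(K)$-linear natural transformations.
\end{prop}

\begin{proof}

Let $\wh\CM$ be the abelian category of linear functors from $\CM^{\on{op}}$ to vector spaces. Then $\CM$ is the category of compact projective objects of $\wh\CM$.

\medskip

By \secref{ss:central}, the monoidal category of free equivariant modules $V\otimes \CO(\ol{Q})$ acts on $\CM$. These modules are compact projective generators of the abelian category $\QCoh^K(\ol{Q})$.
Extending by colimits, we obtain an action of $\QCoh^K(\ol{Q})$ on $\wh\CM$. For $l,m\in \CM$ it is given by
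$$(m\otimes M)(l)=\bigl(\uHom(l,m)\underset{\CO(\ol{Q})}\otimes M\bigr)^K.$$

The groups $\on{Tor}_i(\uHom(l,m),M)$ are modules over $\uEnd(m)$. Every power of $J$ generates the unit ideal of this algebra, so a module over it that is supported on $\ol{Q}-Q$ is zero.
An equivariant module $M$ is flat over $Q$. Hence, the Tor groups vanish for $i>0$, and they vanish for all $i$ if $M|_Q=0$.

\medskip

Thus, $m\otimes -$ is exact, and it inverts every morphism that is invertible over $Q$. By passing to colimits, the second property holds for all objects of $\wh\CM$ in place of $m$. Therefore, the action factors through the
monoidal localization $\QCoh^K(Q)$, which is the category of rational representations of $L$.

\medskip

For a finite-dimensional $E$, the right adjoint of $-\otimes E$ is $-\otimes E^*$, and it preserves colimits. So $-\otimes E$ preserves compact projective objects. This proves (a). Point (b) holds since
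a short exact sequence of projective objects splits.

\medskip

In (c), the colimit-preserving extension of $F$ is linear with respect to the pullback $\QCoh^K(\ol{Q})\to \QCoh^{K'}(\ol{Q}{}')$, and this pullback commutes with restriction to the open orbits.

\end{proof}

\ssec{The semisimple case}

\sssec{}

Let $\Pi$ be a semisimple $K$-category with finite-dimensional Hom spaces. Assume that it is indecomposable, i.e., that for any two irreducible objects $m,m'$, the object $m'$ is a summand of some $m\otimes V$.
Fix an irreducible $m$ and set $B:=\uEnd(m)$.

\medskip

The functor $\uHom(m,-)$ identifies $\Pi$ with the category of finitely generated $K$-equivariant $B$-modules, cf. \cite{Os}. The map $\CZ(\Pi)\to B$ is injective.

\medskip

The algebra $B$ has no proper non-zero $K$-stable ideals. Indeed, a non-zero stable ideal contains the components of a non-zero morphism $m\otimes V\to m$, and such a morphism has a section.

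\medskip

The dimension of $B$ is at most countable. So, by Dixmier's lemma, $\CZ(\Pi)$ acts on any simple $B$-module through a character $c$. For a central transformation $f$ from $V$ to $V'$ we write
$f(c)\in \Hom(V,V')$ for its value at $c$.

\begin{prop} \label{p:center} \hfill

\noindent{\em(a)} Let $c$ be as above, and let $L\subset K$ be its stabilizer. Then the action on $\Pi$ extends to $\Rep(L)$, in such a way that $f=\id\otimes f(c)$ for every central transformation $f$.

\smallskip

\noindent{\em(b)} If $B$ is finite-dimensional, then $\Pi$ is equivalent to the category $\Rep^\beta(K')$ of projective representations, with a fixed multiplier $\beta$, of a subgroup $K'\subset K$ of finite index.
The subgroup $K'$ contains the kernel of the action of $K$ on $B$.
\end{prop}

\begin{proof}

The kernel of the orbit map $\CZ(\Pi)\to \CO(K/L)$ is a stable ideal that annihilates a non-zero $B$-module. It generates a proper stable ideal of $B$, so it is zero.

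\medskip

Choose a finitely generated stable subalgebra $\CO(\ol{Q})\subset \CZ(\Pi)$ such that the stabilizer of the point $c\in \ol{Q}$ is still $L$. The orbit $Q$ of this point is dense, hence open. The ideal $J$
is non-zero, so $JB=B$. It follows that $\Pi$ lives over $Q$, and \propref{p:extend} gives the action of $\Rep(L)$.

\medskip

The entries of a central transformation $f$ are regular functions on $Q$. They become regular on $\ol{Q}$ after multiplication by $J^n$, for $n$ large. By \propref{p:extend}(a), the entries
of the central transformation $f-\id\otimes f(c)$ are then annihilated by $J^n$. Since $J^nB=B$, they vanish. This proves (a).

\medskip

In (b), the radical of $B$ is stable, so it is zero. The group $K$ permutes the simple factors of $B$ transitively. Let $K'$ be the stabilizer of a factor $\End(E)$, and let $\beta$ be the multiplier of
the projective representation $E$ of $K'$. Equivariant $B$-modules are the same as $K'$-equivariant $\End(E)$-modules, and the assertion follows.

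\end{proof}

\ssec{Recognizing a subgroup}

\begin{lem} \label{l:subgroup}
Let $R\subset \CO(K)$ be a subalgebra that is stable under left translations and admits an $R$-linear retraction $\CO(K)\to R$. Then $R=\CO(K/H)$ for a reductive subgroup $H\subset K$.
\end{lem}

\begin{proof}

Let $H$ be the group of right translations that fix $R$ pointwise. Choose a finitely generated stable subalgebra $R_0\subset R$ that gives the same group. Then $K/H$ is a dense open orbit in
$\on{Spec}(R_0)$; let $J$ be the ideal of its complement. We have $J\cdot \CO(K)=\CO(K)$. Applying the retraction, we get $JR=R$.

\medskip

For $f\in J$ we have $(R_0)_f=R_f=\CO(K/H)_f$, and the spectrum of this ring is the locus $f\neq 0$ in $K/H$. So the map $K/H\to \on{Spec}(R)$ is an isomorphism. By Matsushima's criterion, $H$ is reductive.

\end{proof}

\section{The type of a perverse sheaf} \label{s:type}

\ssec{Statement of the result}

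\sssec{}

For a nilpotent orbit $\bO\subset \cg$, choose a Jacobson--Morozov homomorphism $SL_2\to \cG$. Let $\xi\in \bO$ be the image of the standard raising operator, and let $h:\BG_m\to \cG$ be the restriction of this homomorphism to the diagonal torus.
Let $Z_\bO$ be the centralizer of $SL_2$. The weight spaces $V_i$ of $h$ in $V\in \Rep(\cG)$ are representations of $Z_\bO$. We write $\bO'\geq \bO$ if the closure of $\bO'$ contains $\bO$.

\begin{thm} \label{t:main}
Let $Y$ be a Hecke stack. Every irreducible perverse sheaf $\CF$ on $Y$ has a canonical nilpotent orbit $\bO(\CF)$, called its type, with the following properties. Let $\CP_\bO$ be the category of finite direct
sums of irreducible perverse sheaves of type $\bO$.

\smallskip

\noindent{\em(a)} The category $\CP_\bO$ carries a canonical action of $\Rep(Z_\bO)$, denoted $\CF,E\mapsto \CF\otimes E$.

\smallskip

\noindent{\em(b)} For $\CF\in \CP_\bO$ and $V\in \Rep(\cG)$, all constituents of $\CF\star V$ have type $\geq \bO$. The part of type $\bO$ of $\pH^i(\CF\star V)$ is isomorphic to
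$\CF\otimes V_i$, functorially in $\CF$ and $V$.
\end{thm}

Since $\CF\star V$ is a semisimple complex, this gives \eqref{e:intro}. The proof occupies the next three subsections.

\ssec{Definition of the type}

\sssec{}

In this subsection $W$ and $W'$ denote finite-dimensional $\wt{G}$-stable subspaces of $\CO(\cg)$. By \eqref{e:moment}, each $W$ gives a central transformation
$$\alpha_{W,\CK}:\CK\star W\to \CK.$$
A morphism $\CK'\to \CK$ lies in $W\cdot \uHom(\CK',\CK)$ if and only if it factors through $\alpha_{W,\CK}$. This follows by taking invariants in the surjection $W\otimes \uHom\to W\cdot \uHom$.

\medskip

Let $\CF$ be an irreducible perverse sheaf. Then either $\pH^0(\alpha_{W,\CF})=0$, or $\alpha_{W,\CF}$ is a split epimorphism. The class of $W$ of the first kind is closed under sums and subrepresentations.
We let $\fp(\CF)\subset \CO(\cg)$ be their union.

\begin{prop} \label{p:prime}
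The subspace $\fp(\CF)$ is the ideal of the closure of a nilpotent orbit.
\end{prop}

\begin{proof}

The multiplication map $W\otimes W'\to W\cdot W'$ is a split surjection. Composing it with $\alpha_{W\cdot W',\CF}$, we obtain
$$\CF\star W\star W'\longrightarrow \CF\star W'\longrightarrow \CF,$$
where the arrows are $\alpha_{W,\CF}\star \id$ and $\alpha_{W',\CF}$. If $W'\subset \fp(\CF)$, this composition is zero on $\pH^0$. So $\fp(\CF)$ is an ideal, and clearly it does not contain $1$.

\medskip

If neither $W$ nor $W'$ lies in $\fp(\CF)$, both arrows are split epimorphisms, so $W\cdot W'\not\subset \fp(\CF)$. The minimal primes over $\fp(\CF)$ are stable, since $\wt{G}$ is connected, and
some product of them lies in $\fp(\CF)$. Hence, $\fp(\CF)$ is prime.

\medskip

A homogeneous invariant polynomial of degree $d>0$ gives a morphism $\CF[-2d]\to \CF$, which is zero on $\pH^0$. So the zero locus of $\fp(\CF)$ is an irreducible stable closed subset of the nilpotent
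cone. This cone has finitely many orbits, and the assertion follows.

\end{proof}

\sssec{} \label{sss:monotone}

We define $\bO(\CF)$ to be the orbit given by \propref{p:prime}.

\medskip

If $\alpha_{W,\CF}$ is a split epimorphism, then so is $\alpha_{W,\CF\star V}$, because $\alpha_W$ is central. The same then holds for every summand of $\CF\star V$. So, for a constituent $\CG$ of $\CF\star V$,
we have $\fp(\CG)\subset \fp(\CF)$, i.e., $\bO(\CG)\geq \bO(\CF)$. This is the first assertion of \thmref{t:main}(b).

\sssec{} \label{sss:image}

Let $\CK\in \CS(Y)$. Then the image of $\pH^i(\alpha_{W,\CK})$ is the sum of those constituents $\CG$ of $\pH^i(\CK)$ for which $W\not\subset \fp(\CG)$. This follows from the naturality of $\alpha_W$
with respect to the inclusions of, and the projections onto, the summands $\CG[-i]$ of $\CK$.

\ssec{The quotient category attached to an orbit}

\sssec{}

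Fix $\bO$, and let $I\subset \CO(\cg)$ be the ideal of its closure. The semisimple complexes whose constituents have type $\geq \bO$ form a $\wt{G}$-category, by \secref{sss:monotone}. Let $\CS_\bO$ be the
category with the same objects and with morphisms
$$\bigl(\uHom(\CK',\CK)/I\cdot \uHom(\CK',\CK)\bigr)^{\wt{G}}.$$
It is a $\wt{G}$-category, equipped with a homomorphism $\CO(\ol\bO)\to \CZ(\CS_\bO)$.

\medskip

Let $\gr^i(\CK)$ denote the part of type $\bO$ of $\pH^i(\CK)$.

\begin{lem} \label{l:quotient} \hfill

\noindent{\em(a)} The functors $\gr^i$ are defined on $\CS_\bO$, and every object $\CK$ of $\CS_\bO$ is isomorphic to $\bigoplus \gr^i(\CK)[-i]$.

\noindent{\em(b)} Semisimple perverse sheaves of type $\bO$ form a full subcategory of $\CS_\bO$.

\noindent{\em(c)} The category $\CS_\bO$ is idempotent complete and lives over $\bO$.
\end{lem}

\begin{proof}

Choose $W$ that generates $I$. The morphisms to $\CK$ that become zero in $\CS_\bO$ are those that factor through $\alpha_{W,\CK}$. By \secref{sss:image}, they are zero on $\gr^i$.
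If all constituents of $\CK$ have type $>\bO$, then $\alpha_{W,\CK}$ is a split epimorphism, by Sects. \ref{sss:image} and \ref{sss:ss}, so $\CK$ becomes zero. This proves (a) and (b).

\medskip

By (a) and \secref{sss:ss}, the homomorphism $\End_{\CS_\bO}(\CK)\to \prod_i \End(\gr^i(\CK))$ has a section and a nilpotent kernel. So every idempotent is conjugate to one in the image of the section, and
hence splits.

\medskip

Finally, choose $W'$ that generates the ideal of $\ol\bO-\bO$. It does not vanish on any orbit $\geq \bO$. So $\alpha_{W',\CK}$ is a split epimorphism for every object $\CK$, which means that
$\id_\CK\in W'\cdot \uEnd(\CK)$.

\end{proof}

\sssec{} \label{sss:stabilizer}

Let $\wt{Z}\subset \wt{G}$ be the stabilizer of $\xi$. By \propref{p:extend}, the category $\Rep(\wt{Z})$ acts on $\CS_\bO$.

\medskip

The subgroup $Z_\bO\times \BG_m$, where $\BG_m$ is embedded by $t\mapsto (h(t),t)$, is a Levi subgroup of $\wt{Z}$. This copy of $\BG_m$ acts with positive weights on the Lie algebra of the unipotent radical.
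We regard representations of $Z_\bO$ as representations of $\wt{Z}$ by means of the projection $\wt{Z}\to Z_\bO$.

\ssec{Proof of \thmref{t:main}}

The following is the only step of the proof that uses \eqref{e:HL}.

\begin{prop} \label{p:perverse}
For $\CF\in \CP_\bO$ and $E\in \Rep(Z_\bO)$, the object $\CF\otimes E$ of $\CS_\bO$ belongs to $\CP_\bO$.
\end{prop}

\begin{proof}

Consider the functor $F(E):=\gr^\bullet(\CF\otimes E)$ from $\Rep(\wt{Z})$ to graded perverse sheaves. It is exact by \propref{p:extend}(b), and it turns $\langle n\rangle$ into a shift of the grading by $n$.
It sends the morphism $\xi:V\to V\langle -2\rangle$ to $\eta_V$.

\medskip

For a graded object $M$ with a nilpotent operator $\eta$ of degree $2$, set
$$M^{(n)}:=(\ker \eta\cap \on{im}\eta^n)/(\ker \eta\cap \on{im}\eta^{n+1}).$$
If $\eta$ has the hard Lefschetz property, then $M^{(n)}$ is concentrated in degree $n$. By \eqref{e:HL}, this applies to $M=F(V)$.

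\medskip

It also applies to $(V,\xi)$. So the unipotent radical of $\wt{Z}$ acts trivially on $V^{(n)}$, and we have
$$V^{(n)}\simeq E_n\langle n\rangle, \qquad E_n:=\Hom_{SL_2}(\Sym^n(\sfe^2),V)\in \Rep(Z_\bO).$$
By exactness, $F(V^{(n)})\simeq F(V)^{(n)}$. Hence, $F(E_n)$ is concentrated in degree $0$.

\medskip

Every irreducible representation of $Z_\bO$ is a summand of $E_n$ for some $V$ and $n$. So $\CF\otimes E$ is a semisimple perverse sheaf for all $E\in \Rep(Z_\bO)$. It has finite length, because
$$\End(\CF\otimes E)\simeq \Hom(\CF,\CF\otimes E\otimes E^*)$$
is finite-dimensional.

\end{proof}

\sssec{}

This proves \thmref{t:main}(a). The subspaces $\bigoplus_{j\geq i}V_j$ form a $\wt{Z}$-stable filtration of $V$ with subquotients $V_i\langle i\rangle$. The exact functor $F$ sends the $i$-th subquotient to
$\CF\otimes V_i$, placed in degree $i$. Hence, $\gr^i(\CF\star V)\simeq \CF\otimes V_i$, which completes the proof of \thmref{t:main}(b). \qed

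\ssec{Packets}

\sssec{}

Say that two irreducible objects $\CF,\CG$ of $\CP_\bO$ lie in the same \emph{packet} if $\CG$ is a summand of some $\CF\otimes E$. By adjunction and semisimplicity, this is an equivalence relation.
By \thmref{t:main}(b), two irreducible perverse sheaves lie in the same packet if and only if each is a constituent of a Hecke transform of the other.

\medskip

We write $\Pi(\CF)$ for the category of finite sums of members of the packet of $\CF$. It is an indecomposable semisimple $Z_\bO$-category.

\begin{cor} \label{c:amplitude} \hfill

\noindent{\em(a)} Let $\CF$ be irreducible of type $\bO$. Then $\pH^i(\CF\star V)$ contains a member of $\Pi(\CF)$ if and only if $V_i\neq 0$. In particular, the type does not depend on the choice of the determinant line bundle.

\smallskip

\noindent{\em(b)} Let $\CF$ be irreducible of any type. If $\pH^i(\CF\star V)$ has a constituent of type $\bO$, then $|i|$ is at most the highest weight of $h$ in $V$.

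\smallskip

\noindent{\em(c)} Let $P\neq 0$ be a semisimple perverse sheaf and $\chi$ a cocharacter of $\cG$. Suppose that $P\star V\simeq P\otimes V$ for all $V$, where on the right $V$ is a complex of vector spaces, graded by $\chi$.
Then $\chi$ extends to a homomorphism $SL_2\to \cG$.
\end{cor}

\begin{proof}

For $E\neq 0$ we have $\CF\otimes E\neq 0$, since $\CF$ is a summand of $\CF\otimes E\otimes E^*$. This gives (a), because a cocharacter is determined up to conjugacy by its highest weights in all representations.

\medskip

For (b), let $n$ be the highest weight. The matrix entries of the map $\cg\to\End(V)$, $y\mapsto y^{n+1}$, lie in $I$. By \secref{sss:image}, $\eta_V^{n+1}$ is zero on constituents of type $\bO$. Now apply \eqref{e:HL}.

\medskip

For (c), let $\bO$ be minimal among the types of the constituents of $P$. Comparing the parts of type $\bO$ of the two sides, we see that $\chi$ and $h$ have the same set of weights in every $V$. So they are conjugate.

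\end{proof}

\sssec{}

Here are three examples. The intersection cohomology sheaf of $\ol\Bun_N\subset (\ol\Bun_N)_{\infty\cdot x}$ has type $0$, and its packet is $\Rep(\cT)$, by the Hecke property proved in \cite{BG}.
Its pullback to $\Gr_G$ is $\ICs$ up to a shift, by \cite[Sect. 3.2]{Ga1}, and \eqref{e:intro} becomes \eqref{e:model}.

\medskip

The constant sheaf on a component of $\Bun_G$ has the regular orbit as its type. Its packet consists of the constant sheaves on all the components.

\medskip

The last term in \eqref{e:intro} cannot be omitted. Take $G=PGL_2$ and $X=\BP^1$, and let $\IC_n$ be the intersection cohomology sheaf of the closure of the point $\CO\oplus \CO(n)$ of $\Bun_G$. For the standard
representation $V$ we have $\IC_2\star V\simeq \IC_3\oplus \IC_1$. Here $\IC_2$ and $\IC_3$ have type $0$, while $\IC_1$ is constant.

\ssec{Functoriality} \label{ss:funct}

The constructions of this section apply to any full subcategory of $\CS(Y)$ that is closed under shifts, finite sums, summands and Hecke functors. Let $\CS$ and $\CS'$ be two such categories, for groups $G$ and $G'$,
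and let $\delta:\cG'\to \cG$ be a homomorphism. Call a functor $\Phi:\CS\to \CS'$ \emph{admissible} for $\delta$ if it commutes with shifts and with the $\pH^i$, is $\Rep(\cG)$-linear, and takes $\eta_V$ to $\eta_{\delta^*V}$.

\begin{lem} \label{l:funct}
Let $\Phi$ be admissible, let $\CF\in \CS$ be irreducible, and let $\CG$ be a constituent of $\Phi(\CF)$. Then $\delta(\bO(\CG))\subset \bO(\CF)$.
\end{lem}

\begin{proof}

The functor induced by $\Phi$ on de-equivariantizations is $\CO(\cg)$-linear. The morphism $\alpha_{W,\CF}$ is either a split epimorphism or zero on $\pH^0$, and $\Phi$ preserves both properties.
Hence, $W$ vanishes on $\bO(\CF)$ if and only if it vanishes on $\delta(\bO(\CG))$.

\end{proof}

Suppose, moreover, that $\delta$ carries the $SL_2$ of an orbit $\bO'$ to the $SL_2$ of $\bO$, and that $\Phi$ sends objects of type $\geq \bO$ to objects of type $\geq \bO'$. Then \propref{p:extend}(c) shows that the induced
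functor $\CP_\bO\to \CP_{\bO'}$ is $\Rep(Z_\bO)$-linear and respects the isomorphisms of \thmref{t:main}(b).

\section{Relation to the filtration by singular support} \label{s:AG}

In this section $k=\BC$ and $G$ is semisimple. Its results are not used later.

\ssec{Statement of the result}

\sssec{}

By \cite{BF}, the monoidal category $\Sph(G)$ is equivalent to that of perfect $\cG$-equivariant DG modules over $\Sym(\cg[-2])$, and $\Sat(V)$ goes to the free module on $V$.

\medskip

Under this equivalence, the derivation $\eta$ is an invariant element of $\cg\otimes \cg$. It is non-zero on every simple factor, by the hard Lefschetz theorem on $\Gr_G$. We use it to identify
$\Sym(\cg[-2])$ with $\CO(\cg)$. Then morphisms between free modules act on $\CS(Y)$ through \eqref{e:moment}.

\medskip

Let $\Xi$ be a closed stable subset of the nilpotent cone. Call $\CK\in D(Y)$ \emph{$\Xi$-acyclic} if $\CK\star M=0$ for every $M\in \Sph(G)$ whose cohomology is supported on $\Xi$.
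These are the objects right orthogonal to the term of the filtration of \cite{AG} indexed by $\Xi$. For $\Xi=\{0\}$ they are the anti-tempered objects of \cite{FR}.

\begin{thm} \label{t:AG}
A complex $\CK\in D(Y)$ is $\Xi$-acyclic if and only if none of its constituents has type contained in $\Xi$.
\end{thm}

In particular, the $\Xi$-acyclic objects are stable under perverse truncations and subquotients, and the quotient of $D(Y)$ by them inherits a t-structure.

\ssec{Proof of \thmref{t:AG}}

\sssec{} \label{sss:devissage}

We begin with two remarks. First, a constituent of $\pH^n(\CK\star M)$ is a constituent of $\pH^{n-i}(\CF\star M)$ for some $i$ and some constituent $\CF$ of $\pH^i(\CK)$. Indeed, the restriction of $\CK\star M$ to a
quasi-compact open substack depends only on the restriction of $\CK$ to another such substack, and there $\CK$ has finite length.

\medskip

Second, let $M^\bullet$ be a finite resolution of the cohomology of $M$ by free graded equivariant modules. It lifts to a finite filtration of $M$ with free subquotients. For $\CF$ irreducible, we thus get a spectral
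sequence that converges to $\pH^\bullet(\CF\star M)$ and whose first page is obtained by applying $\pH^\bullet$ to the complex $\CF\star M^\bullet$ of objects of $\CS(Y)$.

\sssec{}

Suppose that $\bO(\CF)\not\subset \Xi$ and that $M$ is supported on $\Xi$. For $\CK'\in \CS(Y)$, the cohomology of the complex $\uHom(\CK',\CF)\otimes_{\CO(\cg)}M^\bullet$ is a module over $\uEnd(\CF)$, supported on $\Xi$.
It is zero, since the ideal of $\Xi$ generates the unit ideal of $\uEnd(\CF)$.

\medskip

So the bounded complex $\CF\star M^\bullet$ becomes exact under every functor $\Hom(\CK',-)$, and is therefore contractible. Hence, $\CF\star M=0$. By \secref{sss:devissage}, this proves the ``if'' direction.

\sssec{}

Now let $\CF$ have type $\bO$, and regard the ideal $I$ of $\ol\bO$ as an object of $\Sph(G)$. We claim that constituents of type $\bO$ occur in $\CF\star I$ only in degrees $\geq 2$.

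\medskip

Let $N^*$ be the conormal space to $\bO$ at $\xi$. The weights of $h$ on $\cg/[\cg,\xi]$ are $\leq 0$. So the group $\BG_m$ of \secref{sss:stabilizer} acts on $N^*$ with weights $\geq 2$. The fiber at $\xi$ of a free
resolution of $I$ has cohomology $\Lambda^{p+1}N^*$ in degree $-p$, for $p\geq 0$.

\medskip

The functor $\gr^\bullet(\CF\otimes -)$ is exact. So the part of type $\bO$ of the second page of the spectral sequence has $\gr^\bullet(\CF\otimes \Lambda^{p+1}N^*)$ in column $-p$. By \propref{p:perverse},
this term lies in total degrees $\geq 2(p+1)-p\geq 2$, as claimed.

\sssec{}

Suppose that $\CK$ is $\Xi$-acyclic and has a constituent of type $\bO\subset \Xi$. Take $\bO$ minimal. Let $n$ be the lowest degree in which $\CK$ has a constituent of type $\bO$.

\medskip

Since $\CK\star \CO(\ol\bO)=0$, we have $\CK\simeq \CK\star I$. By minimality and \secref{sss:monotone}, constituents of type $\bO$ of $\CK\star I$ come only from constituents of type $\bO$ of $\CK$.
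So they lie in degrees $\geq n+2$, which is a contradiction. \qed

\section{Parameters of automorphic sheaves} \label{s:global}

Let $X$ be a smooth connected projective curve, and let $D\subset X$ be an effective divisor, possibly empty or non-reduced. Set $U:=X-D$ and fix $x\in U$. In this section $Y$ is the stack of $G$-bundles on $X$ with a
trivialization along $D$. Any other kind of level structure along $D$ can be used without change. We regard $Y$ as a Hecke stack by means of modifications at $x$.

\ssec{Statement of the results}

\sssec{}

Let $\He_V:D(Y)\to D(Y\times U)$ be the Hecke functor with a moving point. We shift the perverse t-structure on $Y\times U$ so that $\CG\boxtimes \sfe$ is perverse whenever $\CG$ is.

\medskip

Let $\Gamma$ be the Tannakian group of the category of semisimple local systems on $U$, with base point $x$. It is pro-reductive. A perverse sheaf on $Y\times U$ will be called \emph{lisse} if it is a sum of objects $\CG\boxtimes \CL$,
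with $\CG$ irreducible and $\CL$ an irreducible local system on $U$. The group $\Gamma$ acts on the fiber of such a sheaf at $x$.

\medskip

An irreducible $\CF$ is \emph{Hecke-lisse} if all $\pH^i(\He_V(\CF))$ are lisse. For $D=\emptyset$ and $k=\BC$, this is equivalent to having nilpotent singular support, see \cite{NY,AGKRRV}.

\medskip

For $\CG\in \CP_\bO$, let $\Lis^i_V(\CG)$ be the sum of the lisse summands $\CG'\boxtimes \CL$ of $\pH^i(\He_V(\CG))$ for which $\CG'$ has type $\bO$. By \thmref{t:main}, its fiber at $x$ is a subobject of $\CG\otimes V_i$.

\sssec{}

A \emph{parameter} of type $\bO$ is a reductive subgroup $H\subset Z_\bO$ together with a homomorphism
$$\sigma:\Gamma\to \on{Norm}(H)/H,$$
where the normalizer is taken in $Z_\bO$. Let $S\subset \on{Norm}(H)$ be the preimage of the centralizer of $\sigma$. It is a reductive group that contains $H$. For $E\in \Rep(Z_\bO)$, the space $E^H$ carries commuting actions of
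$S$ and $\Gamma$.

\medskip

A parameter with $H=\{1\}$ is an Arthur parameter $\psi:\Gamma\times SL_2\to \cG$, and then $S$ is its centralizer $S_\psi$.

\begin{thm} \label{t:global}
Let $\CF$ be an irreducible perverse sheaf on $Y$.

\smallskip

\noindent{\em(a)} The type $\bO$ of $\CF$ does not depend on $x$.

\smallskip

\noindent{\em(b)} There is a parameter $(H,\sigma)$ of type $\bO$ with the following property. The action of $\Rep(Z_\bO)$ on $\Pi(\CF)$ extends to $\Rep(S)$, in such a way that for all $\CG\in \Pi(\CF)$, $V$ and $i$ the fiber
of $\Lis^i_V(\CG)$ at $x$ is the subobject
$$\CG\otimes V_i^H\subset \CG\otimes V_i,$$
with $\Gamma$ acting through $\sigma$. Up to conjugacy, this parameter is unique and does not depend on $x$.

\smallskip

\noindent{\em(c)} If $\CF$ is Hecke-lisse, then $H=\{1\}$.

\smallskip

\noindent{\em(d)} Suppose that $S/H$ is finite. Suppose also either that $H=\{1\}$, or that $k=\BC$ and $x$ lies outside a countable set that depends on $\CF$. Then $\Pi(\CF)\simeq \Rep^\beta(S')$ for a subgroup
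$H\subset S'\subset S$ and a multiplier $\beta$.
\end{thm}

\sssec{}

The next theorem explains the meaning of $H$. Let ${}^t\!\He_V$ be the functor with the same kernel as $\He_V$ and with the two projections to $Y$ interchanged. It differs from $\He_V$ by the Chevalley involution.
By an eigensheaf with eigenvalue a $\cG$-local system $\tau$ on $U$ we mean a perverse sheaf $\CE$ with isomorphisms ${}^t\!\He_V(\CE)\simeq \CE\boxtimes V_\tau$, natural in $V$ and compatible with tensor products.

\begin{thm} \label{t:functoriality}
Let $\CF$ be irreducible, with parameter $(H,\sigma)$. Let $\CE$ be an eigensheaf with eigenvalue $\tau$, and suppose that $H^\bullet_c(Y,\CE\otimes \CF)\neq 0$. Then $\CF$ has type $0$, and $\tau$ admits a reduction to
$\on{Norm}(H)$ that induces $\sigma$.
\end{thm}

\ssec{A moving point and a fixed point}

\sssec{}

Choose an open neighborhood $U'\subset U$ of $x$ with an \'etale map $t:U'\to \BA^1$. Then $t-t(u)$ is a coordinate at every $u\in U'$. So $Y\times U'$ is a Hecke stack in two ways: the first uses modifications at the
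moving point $u$, and the second uses modifications at $x$.

\medskip

Consider the semisimple complexes on $Y\times U'$ that are ULA over $U'$ and have semisimple fibers. This class is closed under summands, under both kinds of Hecke functors, and under tensoring with semisimple local
systems on $U$. On it, restriction to a fiber agrees with nearby cycles, and so commutes with the $\pH^i$.

\medskip

For the first Hecke structure, restriction to the fiber at any $u\in U'$ is admissible. By \lemref{l:funct}, the type of $\CF$ at $u$ equals the type of $\CF\boxtimes \sfe$. Any two points of $U$ lie in a common $U'$,
so this proves \thmref{t:global}(a).

\sssec{} \label{sss:three}

Over $U'-x$ the two kinds of modifications commute, so $Y\times (U'-x)$ is a Hecke stack for $G\times G$. Let $\CS^\circ\subset \CS(Y\times (U'-x))$ be the full subcategory formed by the restrictions of the complexes considered above.
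We have three admissible functors:

\smallskip

\noindent(i) The functor $r:\CS^\circ\to \CS(Y)$ of nearby cycles at $x$, which computes the fiber of the ULA extension. It is admissible for the diagonal map $\cG\to \cG\times \cG$. This is the fusion property of
Hecke functors, with the usual normalization of signs, see \cite[Th\'eor\`eme 1.17]{La}.

\smallskip

\noindent(ii) For a semisimple local system $\CL$ on $U$, the functor $\CG\mapsto \CG\boxtimes \CL$ from $\CS(Y)$ to $\CS^\circ$. It is admissible for the second projection $\cG\times \cG\to \cG$.

\smallskip

\noindent(iii) The endofunctor $-\otimes \CL$ of $\CS^\circ$. It is admissible for the identity map.

\smallskip

Apply \lemref{l:funct} to $r$. If an irreducible $P$ has type $\bO_1\times \bO_2$ and $r(P)\neq 0$, then $\bO_1=\bO_2$, and this is the type of every constituent of $r(P)$. In particular, $\CG\boxtimes \CL$ has type
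$\bO\times \bO$ if $\CG$ has type $\bO$. So the last paragraph of \secref{ss:funct} applies to all three functors.

\sssec{}

Write $Z:=Z_\bO$, and let $\CP^\circ$ be the category $\CP_{\bO\times \bO}$ of $\CS^\circ$. It has two commuting actions $\otimes_1$ and $\otimes_2$ of $\Rep(Z)$. The functor $r:\CP^\circ\to \CP_\bO$ carries each of them to $\otimes$,
and it carries the commutation isomorphism to the symmetry of $\Rep(Z)$. We also have isomorphisms
\begin{equation} \label{e:commute}
(\CG\boxtimes \CL)\otimes_2 E\simeq (\CG\otimes E)\boxtimes \CL, \qquad (P\otimes \CL)\otimes_1 E\simeq (P\otimes_1 E)\otimes \CL,
\end{equation}
which $r$ turns into the tautological ones.

\medskip

Every $P\in \CP^\circ$ is canonically the sum of its lisse part $P^{\on{lis}}$ and an object without lisse summands. The functors $-\otimes_2E$ and $-\otimes \CL$ respect this decomposition, since they and their adjoints preserve lisse objects.

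\medskip

For $\gamma\in \Gamma(\sfe)$, let $\gamma_P$ be the endomorphism of $r(P)$ that is given by the action of $\gamma$ on $r(P^{\on{lis}})$ and by zero on the other summand. It is natural in $P$, and
\begin{equation} \label{e:gamma}
\gamma_{P\otimes_2E}=\gamma_P\otimes \id_E, \qquad \gamma_{P\otimes \CL}=\gamma_P\otimes \gamma|_{\CL_x}.
\end{equation}

\ssec{Construction of the parameter}

\sssec{}

For $\CG\in \CP_\bO$ and $E\in \Rep(Z)$, set $\sT_E(\CG):=(\CG\boxtimes \sfe)\otimes_1E$. Then $r(\sT_E(\CG))=\CG\otimes E$. By \thmref{t:main}(b), the lisse part of $\sT_{V_i}(\CG)$ is $\Lis^i_V(\CG)$. We define
$$m(\gamma)_E:=\gamma_{\sT_E(\CG)}\in \End(\CG\otimes E), \qquad p_E:=m(1)_E.$$
These endomorphisms are natural in $\CG$ and $E$, and $m(\gamma)\circ m(\gamma')=m(\gamma\gamma')$.

\begin{prop} \label{p:monodromy}
Each $m(\gamma)_E$ is a central transformation, and
\begin{equation} \label{e:grouplike}
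m(\gamma)_{E\otimes E'}\circ (p_E\otimes \id_{E'})=m(\gamma)_E\otimes m(\gamma)_{E'}.
\end{equation}
\end{prop}

\begin{proof}

We have $\sT_E(\CG\otimes E')\simeq \sT_E(\CG)\otimes_2E'$, and $r$ takes this isomorphism to the symmetry. So centrality follows from the first formula in \eqref{e:gamma}.

\medskip

Write $\sT_E(\CG)^{\on{lis}}=\bigoplus_j \CG_j\boxtimes \CL_j$. By \eqref{e:commute}, the object $\sT_{E\otimes E'}(\CG)=\sT_E(\CG)\otimes_1E'$ has the summand
$$\sT_E(\CG)^{\on{lis}}\otimes_1E'\simeq \bigoplus_j\, \sT_{E'}(\CG_j)\otimes \CL_j.$$
Its image under $r$ is the image of the projector $p_E\otimes \id_{E'}$. By the second formula in \eqref{e:gamma}, the operator $m(\gamma)_{E\otimes E'}$ acts on the $j$-th term as the product of $m(\gamma)_{E'}$ on
$\CG_j\otimes E'$ and $\gamma$ on $(\CL_j)_x$. This is how the right-hand side of \eqref{e:grouplike} acts. On the kernel of the projector both sides are zero.

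\end{proof}

\sssec{} \label{sss:construction}

Apply \propref{p:center}(a) to the $Z$-category $\Pi(\CF)$. We obtain a character $c$, a subgroup $L\subset Z$, and an action of $\Rep(L)$. The values at $c$ of $p_E$ and $m(\gamma)_E$ are $L$-linear operators on $E$,
natural in $E$, that satisfy \eqref{e:grouplike}.

\medskip

Extend them to $E=\CO(Z)$, with $Z$ acting by right translations, and denote the results by $p$ and $m(\gamma)$. By naturality, they commute with left translations, and \eqref{e:grouplike} gives
$$p(1)=1, \qquad m(\gamma)\bigl(p(a)\cdot b\bigr)=m(\gamma)(a)\cdot m(\gamma)(b).$$
So the image $R$ of $p$ is a subalgebra, $p$ is an $R$-linear retraction onto it, and $\Gamma(\sfe)$ acts on $R$ by algebra automorphisms.

\medskip

By \lemref{l:subgroup}, $R=\CO(Z/H)$ for a reductive subgroup $H$. The group of equivariant automorphisms of $Z/H$ is $\on{Norm}(H)/H$, so we obtain a homomorphism $\sigma$ from $\Gamma(\sfe)$ to this group. It is algebraic, since
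$\Gamma$ acts algebraically on the fibers of lisse objects and evaluation at $c$ is linear.

\medskip

Every $E$ embeds into a sum of copies of $\CO(Z)$. Hence, the image of $p_E(c)$ is $E^H$, and $m(\gamma)_E(c)$ acts on it as $\sigma(\gamma)$. Since these operators are $L$-linear, we have $L\subset S$. We let $\Rep(S)$ act
through $\Rep(L)$. The property required in \thmref{t:global}(b) is now the identity $m(\gamma)_E=\id\otimes m(\gamma)_E(c)$.

\ssec{End of the proof of \thmref{t:global}}

\sssec{Uniqueness}

Let $(H',\sigma')$ be another parameter with the property in (b), and let $S'$ be the corresponding group. Every $S'$-linear map between representations of $Z$ gives a central transformation. So we obtain an equivariant
homomorphism $\CO(Z/S')\to \CZ(\Pi(\CF))$. Its composition with $c$ is a point of the affine variety $Z/S'$. After conjugating $(H',\sigma')$, we may assume that this is the base point.

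\medskip

Let $p'_E$ be the central transformation given by the projection onto $E^{H'}$. Every irreducible $E$ is a summand of some $V_i$. So the property in (b) gives
$$p'_E\circ p_E=p_E, \qquad m(\gamma)_E\circ p'_E=\sigma'(\gamma)\circ p'_E.$$
Evaluating at $c$, we get $E^H=E^{H'}$ for all $E$, with the same action of $\Gamma$. Hence, $(H',\sigma')=(H,\sigma)$.

\sssec{Independence of the point}

Let $x'\in U'$ be a second point. We repeat the construction with two fixed points. Thus, $Y$ is now a Hecke stack for $G^2$, and $Y\times (U'-\{x,x'\})$ is a Hecke stack for $G^3$. There are two functors $r$ and $r'$, of fibers at $x$ and $x'$.

\medskip

Choose a character $c$ for the packet of $\CF$ with respect to $Z\times Z$. As in \secref{sss:construction}, the two functors give parameters $(H,\sigma)$ and $(H',\sigma')$. By uniqueness, these are the parameters of $\CF$ at $x$ and at $x'$.

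\medskip

Let $\gamma$ be an isomorphism between the fiber functors at $x$ and $x'$ on semisimple local systems. It defines a map $r(P)\to r'(P)$, which is zero on the non-lisse part of $P$. The proof of \propref{p:monodromy} applies to this map. It gives central
transformations from $E\boxtimes \sfe$ to $\sfe\boxtimes E$ that satisfy \eqref{e:grouplike}. Their values at $c$ define an equivariant isomorphism of algebras $\CO(Z/H)\to \CO(Z/H')$, whose inverse is given by $\gamma^{-1}$, and which intertwines
$\sigma$ with $\sigma'$. This isomorphism is a right translation, so the two parameters are conjugate. This completes the proof of (b).

\sssec{Proof of (c)}

If $\CF$ is Hecke-lisse, then $\CF\otimes (V_i/V_i^H)=0$ for all $V$ and $i$. So $H$ acts trivially on every $V$.

\sssec{Proof of (d)}

Let $B$ be the algebra $\uEnd(\CF)$, formed with respect to $S$. It has finite multiplicities. By \propref{p:center}(b), it suffices to show that $H$ acts trivially on $B$, for then $B$ is finite-dimensional. For $H=\{1\}$ there is nothing to prove, so let $k=\BC$.

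\medskip

Let $P$ be an irreducible summand of some $\pH^i(\He_V(\CF))$. Suppose that $\Hom(\CF,P|_{Y\times u})\neq 0$ for infinitely many $u$. We claim that $P$ is lisse.

\medskip

Choose a quasi-compact open $Y_0\subset Y$ that meets the support of $\CF$. By generic base change, the spaces $\Hom(\CF|_{Y_0},P|_{Y_0\times u})$ form a non-zero local system $\CL_1$ on a dense open $U_1\subset U$,
and there is a non-zero map $\CF\boxtimes \CL_1\to P$ over $Y_0\times U_1$. Since $P$ is irreducible, it is the product of $\CF$ and an irreducible perverse sheaf on $U$. Since $P$ is ULA, the second factor is a local system. This proves the claim.

\medskip

There are countably many $P$. So, for $x$ outside a countable set, $\CF$ does not occur in the fiber of any non-lisse $P$. By (b), we then have $\Hom(\CF,\CF\otimes (V_i/V_i^H))=0$ for all $V$ and $i$. Every irreducible representation of
$S$ that is non-trivial on $H$ is a summand of some $V_i/V_i^H$. So $H$ acts trivially on $B$. \qed

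\ssec{Proof of \thmref{t:functoriality}}

\sssec{}

Set $\Theta(\CK):=H^\bullet_c(Y,\CE\otimes \CK)$. For a complex on $Y\times U$, let $\Theta_U$ denote the cohomology sheaves of the corresponding direct image with compact supports to $U$. Base change and the projection formula give
\begin{equation} \label{e:Theta}
\Theta_U(\He_V(\CK))\simeq \Theta(\CK)\otimes V_\tau.
\end{equation}

Trivialize $\tau$ at $x$. We get isomorphisms $\Theta(\CK\star V)\simeq \Theta(\CK)\otimes V$, compatible with tensor products. So $\Theta$ extends to the de-equivariantization of $\CS(Y)$. In particular, $\Theta(\CK)$ is a graded
$\CO(\cg)$-module, on which linear functions raise the degree by $2$. Let $\Theta_0(\CK)$ be the subspace annihilated by the ideal $I$ of the origin.

\medskip

The space $H^i_c(Y,\CE\otimes \CF)$ is zero for $i>0$, since its dual is the space of morphisms from $\CE$ to the Verdier dual of $\CF[i]$. Looking at the top non-zero degree, we see that $N:=\Theta_0(\CF)$ is non-zero.
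So $I$ does not generate the unit ideal of $\uEnd(\CF)$, which means that $\CF$ has type $0$.

\sssec{}

The functor $\Theta_0$ descends to the category $\CS_\bO$ for $\bO=0$. So $N$ is a module over the algebra $B$ of the packet $\Pi(\CF)$, and $\Theta_0(\CF\otimes V)=N\otimes V$.

\medskip

Write $\Lis^0_V(\CF)=\bigoplus_j\CG_j\boxtimes \CL_j$, and lift its inclusion into $\pH^0(\He_V(\CF))$ to a morphism to $\He_V(\CF)$. By \eqref{e:Theta}, we obtain a morphism of sums of local systems
$$\bigoplus_j\, \Theta(\CG_j)\otimes \CL_j\to \Theta(\CF)\otimes V_\tau.$$
On the subspaces $\Theta_0$, its fiber at $x$ is the inclusion of the image of $p_V$ into $N\otimes V$. Hence, for every element $\gamma$ of the Tannakian group of all local systems on $U$, we have
$$(\id_N\otimes \tau(\gamma))\circ p_V=m(\gamma)_V \quad \text{on } N\otimes V.$$

This identity passes to a simple subquotient of the $B$-module $N$. Use the character $c$ of that subquotient in \secref{sss:construction}. We find that $\tau(\gamma)$ preserves $V^H$ and acts on it as $\sigma(\gamma)$, for all $V$.
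So $\tau(\gamma)$ normalizes $H$ and lifts $\sigma(\gamma)$. \qed

\section{Irreducible sheaves on the affine Grassmannian} \label{s:Steinberg}

In this section $G$ is adjoint and $Y=\Gr_G$. This is no loss for the study of irreducible sheaves, since the components of the affine Grassmannian of any reductive group are, topologically, among those of its adjoint group.

\ssec{The tensor product theorem}

Following \cite{ABBGM}, we call an irreducible perverse sheaf $\CR$ on $\Gr_G$ \emph{restricted} if $\CR\star V$ is irreducible for every irreducible $V$.

\begin{thm} \label{t:Steinberg}
Every irreducible perverse sheaf on $\Gr_G$ is isomorphic to $\CR\star V^\lambda$ for a unique restricted $\CR$ and a unique dominant coweight $\lambda$.
\end{thm}

\begin{proof}

Convolution with $\Sat(V)$ is t-exact on $\Gr_G$, by \cite[Proposition 6]{Ga2}. By \corref{c:amplitude}(a), every irreducible $\CF$ has type $0$. So $\CF\otimes V=\CF\star V$.

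\medskip

We claim that $\Hom(\CF\star V^\lambda,\CF)=0$ for all but finitely many $\lambda$. Let $T$ be the support of $\CF$, and let $\on{rel}:T\times T\to \fL^+(G)\backslash \Gr_G$ be the relative position map. By adjunction,
$$\Hom(\CF\star V^\lambda,\CF)\simeq \Hom\bigl(\on{rel}^*\Sat(V^\lambda),\mathcal{H}om(\on{pr}_1^*\CF,\on{pr}_2^!\CF)\bigr).$$
The second argument is a bounded complex that does not depend on $\lambda$, and the image of $\on{rel}$ meets finitely many orbits $\Gr^\mu_G$.

\medskip

By \cite{Lu,Ka}, the stalk of $\Sat(V^\lambda)$ on $\Gr^\mu_G$ lives in the degrees $-\dim(\Gr^\mu_G)-2d$ with $d\geq 0$. Its dimension in such a degree is
$$\sum_w\, (-1)^{\ell(w)}\,P_d\bigl(w(\lambda+\rho)-\mu-\rho\bigr),$$
where $w$ runs over the Weyl group and $P_d(\nu)$ is the number of ways to write $\nu$ as a sum of $d$ positive roots of $\cG$. For fixed $\mu$ and $d$, this is zero for almost all $\lambda$. So, for any $n$, the complex
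$\on{rel}^*\Sat(V^\lambda)$ lies in degrees $\leq -n$ for almost all $\lambda$. The claim follows.

\medskip

Thus, the algebra $B$ of the packet $\Pi(\CF)$ is finite-dimensional. The group $\cG$ is connected and simply connected, so \propref{p:center}(b) gives an equivalence of module categories $\Pi(\CF)\simeq \Rep(\cG)$.
The only restricted object of $\Rep(\cG)$ is the trivial representation, and the theorem follows.

\end{proof}

\ssec{The semi-infinite flag space}

\sssec{}

Let $\on{Hecke}(\Gr_G)$ be the abelian category of modules over the algebra $\CO(\cG)$ in the ind-completion of the category of perverse sheaves on $\Gr_G$. In setting (iii) we only take sheaves whose constituents are
as in \secref{sss:contexts}. This is the category of Hecke eigensheaves on $\Gr_G$.

\medskip

The group $\cG$ acts on it. The $\cT$-equivariant objects form the graded Hecke category, which is the model considered in \cite{ABBGM} for perverse sheaves on the semi-infinite flag space.
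The Iwahori-monodromic part of these categories is described in {\it loc.~cit.} For the general case, compare \cite[Conjecture 1.3.7]{ABBGM}.

\begin{cor} \label{c:Hecke} \hfill

\noindent{\em(a)} The assignment $\CR\mapsto \CR\star \CO(\cG)$ is a bijection between restricted perverse sheaves and irreducible objects of $\on{Hecke}(\Gr_G)$.

\smallskip

\noindent{\em(b)} For every perverse sheaf $\CF$, the object $\CF\star \CO(\cG)$ has finite length. Hence, every object of $\on{Hecke}(\Gr_G)$ is the union of its subobjects of finite length.

\smallskip

\noindent{\em(c)} The irreducible objects of the graded Hecke category are the twists of the objects $\CR\star \CO(\cG)$ by characters of $\cT$, and these are pairwise non-isomorphic.
\end{cor}

\begin{proof}

The functor $\CR\star -$ identifies $\Rep(\cG)$ with a full subcategory of perverse sheaves that is closed under subobjects. So a submodule of $\CR\star \CO(\cG)$ comes from a $\cG$-stable ideal of $\CO(\cG)$.
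Hence, $\CR\star \CO(\cG)$ is irreducible, with scalar endomorphisms. Different $\CR$ lie in different packets, and so give non-isomorphic objects.

\medskip

The object $(\CR\star V)\star \CO(\cG)$ is a sum of $\dim(V)$ copies of $\CR\star \CO(\cG)$. In the graded category, the copies are twisted by the weights of $V$. The functor $-\star \CO(\cG)$ is exact, and every module is
a sum of images of objects $\CF\star \CO(\cG)$, twisted by characters in the graded case. All three assertions now follow from \thmref{t:Steinberg}.

\end{proof}

\end{document}
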